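\documentclass[12pt]{amsart}
\usepackage[a4paper, total={156mm, 224mm}, centering]{geometry}
\usepackage{amssymb,mathtools,microtype,hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\Pone}{\mathbb{P}^{1}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cyc}{\mathrm{Cyc}}
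\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}

\title[Reconstruction from one level and from lengths]{Generic reconstruction of rational maps from one multiplier level and from multiplier lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d,n\geq2$. We show that, in every characteristic, a generic rational map of degree $d$ is determined up to conjugacy by the multipliers at the fixed points of its $n$th iterate alone. The corresponding morphism on $\sM_d$ is birational to the closure of its image when the characteristic does not divide $2n$. We compute its degree in all other cases, and for every combination of levels. This extends Zhang's theorem on levels one and two and answers Zhang's question on pairs of levels. Over $\C$, we then prove that outside a proper Zariski closed subset of $\sM_d$, the absolute values of the multipliers determine a map up to conjugacy and complex conjugation, as conjectured by Ji and Xie. The proofs use a degeneration with $d$ independent scales and a rigidity theorem for the Galois action on periodic cycles.
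\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We fix an integer $d\geq2$ and an algebraically closed field $k$ of arbitrary characteristic $p\geq0$.

\subsection{Multiplier spectra and the main theorems}
Let $\Rat_d$ be the space of rational maps of degree $d$, and let $\sM_d$ be its quotient by conjugacy, constructed over $\Z$ by Silverman \cite{Sil98}. Over $k$ it is an irreducible affine variety of dimension $2d-2$, whose points are the conjugacy classes $[f]$. An \emph{$n$-cycle} of $f$ is a periodic orbit $O$ with exactly $n$ points, and $\rho_f(O)$ denotes its multiplier. Counting fixed points with multiplicity, put
\[
\Phi_{n,f}(T):=\prod_{z\in\Fix(f^{\circ n})}\bigl(T-(f^{\circ n})'(z)\bigr).
\]
The elementary symmetric functions of its roots define a morphism
\[
S_n:\sM_d\to\A^{d^n+1},
\]
the \emph{$n$th level} of the multiplier spectrum; see \cite[\S~4.5]{Sil07}. For a finite set $A$ of positive integers, we write $S_A=(S_n)_{n\in A}$. We call $S_A$ \emph{generically injective} if $S_A^{-1}(S_A(x))=\{x\}$ for all $x$ in a nonempty Zariski open subset of $\sM_{d,k}$, the fiber being taken in the whole moduli space.

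Over $\C$, McMullen \cite{McM87} showed that all levels together determine a map up to finitely many choices, flexible Latt\`es maps excepted. Ji and Xie \cite[Theorem~1.3]{JX25} showed that they determine a generic map uniquely, and conjectured that levels one and two are enough. This was known for $d=2$ by Milnor \cite{Mil93} and for $d=3$ by Gotou \cite{Got23}, and Huguin \cite{Hug24} established the analogue for polynomials. Zhang \cite[Theorem~1.1]{Zha26} settled the conjecture by proving that $(S_1,S_2)$ is birational to the closure of its image whenever $p\neq2$. The same paper sketches a variant for $p=2$ and asks whether every pair of levels is generically injective \cite[\S~4.3 and Question~5.6]{Zha26}. For a single level $n\geq2$, generic finiteness over $\C$ follows from Gorbovickis's theorem on the algebraic independence of multipliers \cite{Gor26}.

Our first theorem says that any one level other than the first suffices, in every characteristic. Let $q(n)$ be the largest power of $p$ dividing $n$, with $q(n)=1$ if $p=0$. Set
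\[
\delta:=2\quad\text{if }p=2,\qquad\delta:=1\quad\text{otherwise}.
\]

\begin{theorem}\label{thm:main}
Let $F$ be a field of characteristic $p\geq0$, and let $A$ be a finite set of positive integers containing an integer $\geq2$. Put
\[
q_0:=\min_{n\in A}q(n),\qquad q_1:=\min_{n\in A,\ n\geq2}q(n).
\]
Then $F(\sM_d)$ is a purely inseparable extension of degree
\[
q_0^{\,d}\,(\delta q_1)^{d-2}
\]
of the subfield $F(S_A)$ generated by the coordinates of $S_A$. In particular, for every $n\geq2$:
\begin{enumerate}
\item $S_n$ is generically injective over every algebraically closed field;
\item $S_n$ is birational to the closure of its image if $p\nmid2n$.
\end{enumerate}
\end{theorem}

For $A=\{1,2\}$ this gives Zhang's theorem when $p\neq2$, and proves the degree $4^{d-2}$ stated in \cite[\S~4.3]{Zha26} when $p=2$.

Over $\C$ one can also forget the arguments of the multipliers. Let $L_n(f)$ be the multiset of absolute values of the roots of $\Phi_{n,f}$. The \emph{length spectrum} $(L_n(f))_{n\geq1}$ does not distinguish $f$ from the map $\overline f$ with complex conjugate coefficients. Ji and Xie proved that it has finite fibers away from the flexible Latt\`es locus \cite[Theorem~1.5]{JX23}. They conjectured that $\overline f$ is generically the only ambiguity \cite[Conjecture~1.9]{JX25}. Our second theorem proves their conjecture.

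\begin{theorem}\label{thm:length}
Let $P$ be an infinite set of primes. There are a finite subset $P_0\subset P$ and a proper Zariski closed subset $\sE\subsetneq\sM_d$, defined over $\Q$, with the following property. If $[f]\in\sM_d(\C)\setminus\sE(\C)$ and $[g]\in\sM_d(\C)$ satisfy $L_n(f)=L_n(g)$ for all $n\in P_0$, then
\[
[g]=[f]\quad\text{or}\quad[g]=[\overline f].
\]
\end{theorem}

\begin{remark}
The proof gives no bound on $P_0$. The version with levels one and two proposed in \cite[Conjecture~5.5]{Zha26} fails for $d=3,4$; see Proposition~\ref{prop:false}.
\end{remark}

The passage from Theorem~\ref{thm:main} to Theorem~\ref{thm:length} goes through a statement in which multipliers do not appear. Let $K$ be a finitely generated extension of $\C$. We call $f\in\Rat_d(K)$ \emph{generic} if $[f]$ lies over the generic point of $\sM_{d,\C}$. Let $\Cyc_n(f)$ be the set of $n$-cycles of $f$ in $\Pone(\overline K)$.

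\begin{theorem}\label{thm:galois}
Let $f,g\in\Rat_d(K)$ with $f$ generic. Suppose that $\Cyc_n(f)$ and $\Cyc_n(g)$ are isomorphic $\Gal(\overline K/K)$-sets for infinitely many primes $n$. Then $[f]=[g]$.
\end{theorem}

\subsection{Idea of the proofs}
The proof of Theorem~\ref{thm:main} takes three ideas from \cite{Zha26}: the normal form in terms of fixed points $x_i$ and their indices $c_i$, the labeling of cycles by the leading terms of their multipliers as the $c_i$ tend to zero, and the use of a deepest cluster of a competing configuration. Related degenerations appear in \cite{Gor26}.

We let $c_1,\ldots,c_d$ tend to zero at independent rates. The cycle with itinerary $(i,\ldots,i,j)$ is then recognized by the absolute value of its multiplier, and the part of that multiplier which depends on the configuration has one dominant monomial. Comparing these monomials both excludes collisions and recovers the configuration, in all characteristics. This replaces the factorization argument and the cluster identity of \cite{Zha26}. Level one is not needed, because the simple roots of $\Phi_{n,f}$ give the fixed-point multipliers up to roots of unity, and the index formula removes the ambiguity.

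In Theorem~\ref{thm:galois}, we view $f$ and $g$ as families over a common base. The covers given by their cycles ramify at parabolic parameters, so the two families have the same bifurcation locus. We find a parameter at which both have $2d-2$ attracting cycles. We then compare hyperbolic components on a curve along which $2d-3$ of the multipliers are constant. Curves with one free critical point are also central in \cite{JX25}. The comparison shows that the period-$n$ multipliers of $f$ and $g$ differ by an automorphism of the disc. The index formula forces it to be the identity, and Theorem~\ref{thm:main} applies.

Finally, an equality of lengths is a multiplicative relation among multipliers of $f,\overline f,g,\overline g$. The Galois action on the $n$-cycles of a generic $f$ contains a large alternating group. The relation can hold only if this group also acts on the cycles of $g$ or of $\overline g$, which reduces Theorem~\ref{thm:length} to Theorem~\ref{thm:galois}.

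\subsection{Organization}
The expansion of multipliers is obtained in Section~\ref{sec:deg}. Theorems~\ref{thm:main}, \ref{thm:galois} and~\ref{thm:length} are proved in Sections~\ref{sec:rec}, \ref{sec:galois} and~\ref{sec:length}, respectively. Consequences and remaining problems are collected in Section~\ref{sec:app}.

\section{Fixed indices and the degeneration of cycles}\label{sec:deg}
\subsection{The normal form and the absolute value}
Suppose that a map $g$ of degree $d$ has $d+1$ distinct fixed points $y_0=\infty,y_1,\ldots,y_d$, with multipliers $\lambda_i$ and indices $c_i=1/(1-\lambda_i)$. The function $1/(z-g(z))$ vanishes at infinity, and its poles are simple poles at $y_1,\ldots,y_d$ with residues $c_1,\ldots,c_d$. Hence $g$ equals
\begin{equation}\label{eq:nf}
f_y(z):=z-\frac1{R_y(z)},\qquad R_y(z):=\sum_{i=1}^d\frac{c_i}{z-y_i}.
\end{equation}
Computing the multiplier at infinity gives the \emph{index formula} $\sum_{i=0}^dc_i=1$. Conversely, distinct $y_1,\ldots,y_d$ and nonzero $c_0,\ldots,c_d$ of sum $1$ define such a map by \eqref{eq:nf}. This is \cite[Proposition~2.1]{Zha26}, whose proof does not use the characteristic. An affine change of the configuration $y$ conjugates $f_y$.

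In this section and the next, $c_1,\ldots,c_d,x_3,\ldots,x_d$ are independent variables over $k$, and
\[
c_0:=1-\sum_{i=1}^dc_i,\quad\lambda_i:=1-\frac1{c_i},\quad x:=(0,1,x_3,\ldots,x_d),\quad E:=k(c,x).
\]
Consider the open subset of $\sM_d$ on which the fixed-point multipliers are distinct and different from $1$. Already over $\Z$, the normal form identifies it with the quotient of an open subset of the $(c,x)$-space by the relabeling action of $\mathfrak S_{d+1}$. This action is free, as it permutes the distinct $c_i$. Thus $[f_x]$ lies over the generic point of $\sM_{d,k}$, and $E/k(\sM_d)$ is finite Galois.

Choose multiplicatively independent real numbers
\[
1>|c_1|>|c_2|>\cdots>|c_d|>0.
\]
They define a non-archimedean absolute value on $k(x)[[c_1,\ldots,c_d]]$, trivial on $k(x)$: the absolute value of a series is that of its largest monomial. Let $\Omega$ be a complete algebraically closed valued field containing this ring.

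A \emph{cluster} of a configuration $y\in\Omega^d$ is a set $C\subseteq\{1,\ldots,d\}$ with at least two elements such that
\[
|y_i-y_j|=1\quad(i\neq j\text{ in }C),\qquad|y_i-y_r|>1\quad(i\in C,\ r\notin C).
\]
The whole set $\{1,\ldots,d\}$ is a cluster of $x$. When an ordered pair $(i,j)$ of distinct indices is given, we write
\[
u_r:=\frac{y_i-y_j}{y_i-y_r},\qquad v_r:=\frac{y_j-y_i}{y_j-y_r}\qquad(r\neq i,j).
\]
These satisfy $u_r+v_r=u_rv_r$. If $i,j\in C$, then $u_r,v_r$ have absolute value $1$ for $r\in C$, and absolute value less than $1$ for $r\notin C$.

\subsection{The cycle expansion}
For $n=2$, the leading terms below correspond to those in \cite[Proposition~2.3 and \S~4.3]{Zha26}.

\begin{proposition}\label{prop:exp}
Let $n\geq2$, and let $C$ be a cluster of $y$.

\textup{(1)} For each word $w=(w_l)_{l\in\Z/n}$ with letters in $C$, there are points $z_l\in\Omega$ with
\[
|z_l-y_{w_l}|<1,\qquad f_y(z_l)=z_{l+1},\qquad|(f_y^{\circ n})'(z_0)|=\prod_l|c_{w_l}|^{-1}.
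\]

\textup{(2)} For $i\neq j$ in $C$, the multiplier $\rho_{ij}(y)$ attached to the word $(i,\ldots,i,j)$ satisfies
\[
(-1)^nc_i^{n-1}c_j\,\rho_{ij}(y)=h(c_i,c_j)+N_{ij}(y).
\]
Here $h$ is a power series independent of $y$, and $N_{ij}(y)$ is a power series in $c_1,\ldots,c_d$. Each monomial of $N_{ij}(y)$ has degree at least $\delta$ and is divisible by some $c_r$ with $r\neq i,j$. Its coefficient is a polynomial over the prime field, independent of $y$ and $C$, in those $u_r^\delta,v_r^\delta$ for which $c_r$ divides the monomial. The part of degree $\delta$ of $N_{ij}(y)$ is
\begin{equation}\label{eq:lead}
\begin{cases}
-2\sum_{r\neq i,j}u_rv_r\,c_r&\text{if }p\neq2,\\[3pt]
\sum_{r\neq i,j}c_r\bigl((c_i+c_r)u_r^2+(c_j+c_r)v_r^2\bigr)&\text{if }p=2.
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
(1). Write $z_l=y_{w_l}+c_{w_l}e_l$ with unknowns $e_l$, and put
\[
H_l:=\sum_{r\neq w_l}\frac{c_r}{z_l-y_r},\qquad G_l:=\sum_{r\neq w_l}\frac{c_r}{(z_l-y_r)^2}.
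\]
Then $f_y(z_l)=z_l-e_l/(1+e_lH_l)$, so the equations $f_y(z_l)=z_{l+1}$ become
\begin{equation}\label{eq:fix}
e_l=(z_l-z_{l+1})(1+e_lH_l).
\end{equation}
From $f_y'=1+R_y'/R_y^2$ we obtain
\begin{equation}\label{eq:der}
-c_{w_l}f_y'(z_l)=\frac{1+c_{w_l}e_l^2G_l}{(1+e_lH_l)^2}-c_{w_l}.
\end{equation}

Treat $c_1,\ldots,c_d$ as formal variables and expand each $1/(z_l-y_r)$ as a geometric series. The right side of \eqref{eq:fix} is congruent to $y_{w_l}-y_{w_{l+1}}$ modulo the ideal $(c)$, whatever the $e_l$ are, and it defines a $(c)$-adic contraction. So \eqref{eq:fix} has a unique solution in power series. The coefficients are universal integer polynomials in the quantities $y_a-y_b$ and $1/(y_a-y_r)$, where $a,b$ are letters of $w$ and $r\neq a$. These have absolute value at most $1$, so the series converge in $\Omega$. The right side of \eqref{eq:der} has constant term $1$, which proves (1).

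(2). After multiplying $y$ by a unit, we may assume $y_i-y_j=1$. The quantities above are then $0$, $\pm1$, $u_r$ and $-v_r$. Setting $c_r=0$ removes $u_r$ and $v_r$ from \eqref{eq:fix} and \eqref{eq:der}. Hence, in the product of the series \eqref{eq:der}, they occur only in the coefficients of monomials divisible by $c_r$. Let $h$ collect the monomials in $c_i,c_j$ alone, and let $N_{ij}$ be the rest.

Modulo $(c)$, we have $e_l\equiv y_i-y_j$ at the last letter $i$, $e_l\equiv y_j-y_i$ at the letter $j$, and $e_l\equiv0$ elsewhere. The linear parts of $e_lH_l$ are accordingly
\[
c_j+\sum_{r\neq i,j}u_rc_r,\qquad c_i+\sum_{r\neq i,j}v_rc_r,\qquad0.
\]
Modulo $(c)^2$, the series \eqref{eq:der} equals $1-c_{w_l}-2e_lH_l$. Together with $u_r+v_r=u_rv_r$, this proves (2) for $p\neq2$.

If $p=2$, then \eqref{eq:der} equals $1+c_{w_l}+e_l^2(c_{w_l}G_l+H_l^2)$ modulo $(c)^3$. So $N_{ij}$ has no linear part, and its quadratic part is as in \eqref{eq:lead}. Moreover, \eqref{eq:der} is a rational expression in the $c_r$ and the squares $e_l^2$ and $(z_l-y_r)^{-2}$. All its coefficients are therefore polynomials in the $u_r^2$ and $v_r^2$.
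\end{proof}

\begin{corollary}\label{cor:roots}
Let $n\geq2$. No root of $\Phi_{n,f_x}$ equals $0$ or $1$. The elements $\lambda_0^n,\ldots,\lambda_d^n$ are distinct simple roots. For $i\neq j$, the only root of absolute value $|c_i^{n-1}c_j|^{-1}$ is $\rho_{ij}(x)$, and it has multiplicity $n$.
\end{corollary}
\begin{proof}
The $d^n$ words give $d^n$ fixed points of $f_x^{\circ n}$ with distinct itineraries. The remaining fixed point is $\infty$, and $|\lambda_0|=|c_1|<1$. By multiplicative independence, the absolute value of the multiplier attached to a word determines how often each letter occurs. A word with $n$ letters $i$ is unique. The words with $n-1$ letters $i$ and one letter $j$ are the $n$ rotations of $(i,\ldots,i,j)$, and they give one $n$-cycle.
\end{proof}

\section{Reconstruction from one level}\label{sec:rec}
\subsection{Recovering the indices}
\begin{lemma}\label{lem:ind}
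Let $n\geq2$. If $g\in\Rat_d(\Omega)$ satisfies $S_n(g)=S_n(f_x)$, then $g$ is conjugate to a map $f_y$ with the same indices $c_0,\ldots,c_d$.
\end{lemma}
\begin{proof}
All points of a cycle have the same multiplier, so a simple root of $\Phi_{n,g}$ comes from a fixed point of $g$. By Corollary~\ref{cor:roots}, $g$ has $d+1$ distinct fixed points, with multipliers $\zeta_i\lambda_i$, where $\zeta_i\in k$ and $\zeta_i^n=1$. The index formula for $g$ reads
\[
\sum_{i=0}^d\frac{c_i}{(1-\zeta_i)c_i+\zeta_i}=1.
\]
This is an identity of rational functions on the hyperplane $\sum_ic_i=1$. If $\zeta_i\neq1$, the $i$th term has a pole along a divisor on which $c_i$ is constant. Since $d\geq2$, no other term has a pole there. Hence every $\zeta_i$ equals $1$, and \eqref{eq:nf} applies.
\end{proof}

\subsection{Recovering the configuration}
\begin{proposition}\label{prop:conf}
Let $n\geq2$. If a configuration $y\in\Omega^d$ satisfies $S_n(f_y)=S_n(f_x)$, then $y$ is affinely equivalent to $x$.
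\end{proposition}
\begin{proof}
We may assume $d\geq3$. Rescale $y$ so that $\min_{i\neq j}|y_i-y_j|=1$. Then $|y_i-y_j|\leq1$ is an equivalence relation on the indices. Choose a class $C$ with at least two elements; it is a cluster. Proposition~\ref{prop:exp} and Corollary~\ref{cor:roots} give $\rho_{ij}(y)=\rho_{ij}(x)$, and hence
\begin{equation}\label{eq:N}
N_{ij}(y)=N_{ij}(x)\qquad(i\neq j\text{ in }C).
\end{equation}

Let $s\neq i,j$, and suppose that $s=1$ or $i=1$. By \eqref{eq:lead}, the coefficient of $c_1^{\delta-1}c_s$ in $N_{ij}$ is
\begin{equation}\label{eq:coef}
-2u_sv_s\quad(p\neq2),\qquad(u_1v_1)^2\quad(p=2,\ s=1),\qquad u_s^2\quad(p=2,\ i=1).
\end{equation}
It is a unit for $x$, and it is a unit for $y$ exactly when $s\in C$. If $s$ is the least index different from $i,j$, then $c_1^{\delta-1}c_s$ is strictly larger than all other monomials of $N_{ij}$. In that case \eqref{eq:N} shows that \eqref{eq:coef} has the same reduction for $y$ as for $x$, and in particular $s\in C$.

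\smallskip
\emph{Step 1: the reduction of the cluster.}
If $1\notin C$, the last statement applied to any pair in $C$ is a contradiction. So $1\in C$. In the same way a pair $(1,j)$ shows that $2\in C$, and the pair $(1,2)$ shows that $3\in C$. After an isometric affine change, $(y_1,y_2)=(0,1)$.

Let $l\in C$ with $l\geq3$. We have
\begin{equation}\label{eq:uv}
\begin{aligned}
&u_1v_1=2-y_l-y_l^{-1}&&\text{for the pair }(2,l),\\
&u_2=y_l,\quad u_2v_2=y_l^2/(y_l-1)&&\text{for the pair }(1,l).
\end{aligned}
\end{equation}
If $p=2$, the second pair gives $\bar y_l^{\,2}=x_l^2$ in the residue field. If $p\neq2$, the two pairs give
\[
\bar y_l\in\{x_l,\,1/x_l\}\cap\{x_l,\,x_l/(x_l-1)\}.
\]
Since $x_l$ is transcendental over $k$, we get $\bar y_l=x_l$ in both cases. Put
\[
\eta:=\max_{l\in C}|y_l-x_l|<1,\qquad\gamma:=\max_{r\notin C}|c_r|,
\]
with $\gamma=0$ if $C=\{1,\ldots,d\}$.

\smallskip
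\emph{Step 2: both $\eta$ and $\gamma$ vanish.}
Call a monomial \emph{inner} if it involves only variables $c_r$ with $r\in C$, and \emph{outer} otherwise. For $i,j,r\in C$, the values of $u_r$ and $v_r$ at $y$ and at $x$ differ by at most $\eta$. So in $N_{ij}(y)-N_{ij}(x)$, the coefficient of an inner monomial has absolute value at most $\eta^\delta$. An outer term has absolute value at most $|c_1|^{\delta-1}\gamma$.

We claim that
\begin{equation}\label{eq:eta}
|c_1|\,\eta^\delta\leq\gamma.
\end{equation}
Suppose $\eta>0$, and choose $l\in C$ with $|y_l-x_l|=\eta$. We have
\[
(y_l+y_l^{-1})-(x_l+x_l^{-1})=(y_l-x_l)\bigl(1-(x_ly_l)^{-1}\bigr),
\]
and the last factor is a unit. By \eqref{eq:coef} and \eqref{eq:uv}, the term in $c_1^\delta$ of $N_{2l}(y)-N_{2l}(x)$ has absolute value $|c_1|^\delta\eta^\delta$. All other inner terms are smaller. Since the total is zero, \eqref{eq:eta} follows.

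Now suppose that $\gamma=|c_s|$ for some $s\notin C$, and consider $N_{12}(y)-N_{12}(x)$. The coefficient of $c_1^{\delta-1}c_s$ is the difference of a nonunit and a unit, so this term has absolute value $|c_1|^{\delta-1}\gamma$. All other outer terms are smaller. Each inner monomial is divisible by some $c_r$ with $r\geq3$. By \eqref{eq:eta}, each inner term is therefore at most
\[
|c_1|^{\delta-1}|c_3|\,\eta^\delta<|c_1|^{\delta-1}\gamma.
\]
This contradicts \eqref{eq:N}. Hence $C=\{1,\ldots,d\}$ and $\gamma=0$. Now \eqref{eq:eta} gives $y=x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We first identify the inseparability of a single level. We write $c^q$ and $x^q$ for the tuples of $q$th powers.

\begin{lemma}\label{lem:sep}
Let $n\geq2$ and $q=q(n)$. Then $k(c^q,x^{\delta q})$ contains $k(S_n)$ and is separable algebraic over it.
\end{lemma}
\begin{proof}
The inclusion needs proof only for $p>0$. The fixed points of $f_x^{\circ n}$ are simple, so they are separable over $E$. We have
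\[
\Phi_{n,f_x}(T)=\prod_O\bigl(T-\rho_{f_x}(O)^{n/\#O}\bigr)^{\#O},
\]
where $O$ runs over the cycles of length dividing $n$. The factor indexed by $O$ has coefficients in $\mathbb F_p[\rho_{f_x}(O)^q]$. So each coefficient of $\Phi_{n,f_x}$ is $\theta^q$ for some polynomial $\theta$ over $\mathbb F_p$ in the multipliers. Being both separable and purely inseparable over $E$, the element $\theta$ lies in $E$.

If $p=2$, then $f_x'=1+R_x'/R_x^2$ is a rational function of $c$, $x^2$ and $z^2$. Thus the derivations $\partial/\partial x_l$, extended to the separable closure of $E$, kill all these multipliers. Hence $\theta\in k(c,x^2)$. This proves the inclusion in all cases.

Next put $X_l=x_l^\delta$. We show that the $X_l$ are separable algebraic over
\[
E_1:=k\bigl(c,\rho_{23}(x),\ldots,\rho_{2d}(x)\bigr).
\]
By Proposition~\ref{prop:exp}, the $\rho_{2l}(x)$ lie in the fraction field of $k(X)[[c]]$, which is separable over $k(c,X)$. They are also algebraic over $k(c,X)$. So $dX_3,\ldots,dX_d$ form a basis of the differentials of $E_1(X)$ over $k(c)$. By \eqref{eq:coef} and \eqref{eq:uv}, the coefficient of $c_1^\delta$ in $\partial N_{2l}(x)/\partial X_r$ is zero for $r\neq l$, and is a nonzero multiple of $1-X_l^{-2}$ for $r=l$. Hence $c_1^{\delta(d-2)}$ has a nonzero coefficient in
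\[
\det\bigl(\partial N_{2l}(x)/\partial X_r\bigr)_{3\leq l,r\leq d}.
\]
Thus the $d\rho_{2l}(x)$ also form a basis, and $E_1(X)/E_1$ is separable algebraic. Raising to the power $q$, we see that the $x_l^{\delta q}$ are separable over the field generated over $k$ by the $c_i^q$ and the $\rho_{2l}(x)^q$.

It remains to check that these generators are separable over $k(S_n)$. The inseparable degree of a root of a polynomial divides its multiplicity. By Corollary~\ref{cor:roots}, $\rho_{2l}(x)^q$ and $\lambda_i^n$ are therefore separable over $k(S_n)$. Since $p\nmid n/q$, so is $\lambda_i^q$, and hence so is $c_i^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $F=k$. By Lemma~\ref{lem:ind} and Proposition~\ref{prop:conf}, the fiber of $S_A$ through $[f_x]$ has only one $\Omega$-point. As $[f_x]$ lies over the generic point, the extension $k(\sM_d)/k(S_A)$ is finite and purely inseparable. So $S_A$ is finite and radicial over a dense open subset of the closure of its image. This gives generic injectivity.

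The field $k(c)$ is separable over $k(S_1)$, because the $\lambda_i$ are distinct. Together with Lemma~\ref{lem:sep}, this shows that
\[
E':=k(c^{q_0},x^{\delta q_1})
\]
is a separable algebraic extension of $k(S_A)$. The extension $E/E'$ is purely inseparable of degree $q_0^d(\delta q_1)^{d-2}$. This number is therefore the inseparable degree of $E/k(S_A)$. Since $E/k(\sM_d)$ is separable, it equals $[k(\sM_d):k(S_A)]$.

For general $F$, the formation of the closure of the image commutes with base change to $\overline F$. The generic degree and generic radiciality can both be checked after this base change.
\end{proof}

\section{Rigidity of the Galois action on cycles}\label{sec:galois}
From now on the base field is $\C$. We put $m:=2d-2$ and write $\D$ for the unit disc.

\subsection{Results from complex dynamics}
A holomorphic family of rational maps is \emph{stable} if its Julia sets locally move by a holomorphic motion that conjugates the dynamics. The complement of the largest stable open set is the \emph{bifurcation locus}. We use the following known results.

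\begin{enumerate}
\item[(A)] A map of degree $d$ has finitely many nonrepelling cycles, and at most $m$ attracting or parabolic ones. If it has $m$ attracting cycles, it is hyperbolic \cite{Mil06}. The periodic points whose exact periods lie in a given infinite set accumulate exactly on the Julia set; this follows from their equidistribution \cite{Lyu83}.
\item[(B)] A family is stable if and only if all its indifferent cycles are persistently indifferent. Families of hyperbolic maps are stable. A holomorphic motion of a set extends to its closure \cite{MSS83}, \cite[Chapter~4]{McM94}.
\item[(C)] A stable algebraic family over an irreducible quasi-projective variety is constant in $\sM_d$ or consists of flexible Latt\`es maps \cite{McM87}. A nonempty bifurcation locus in a connected complex manifold has full Hausdorff dimension \cite{McM00}.
\item[(D)] Near a map with $m$ attracting cycles and no nontrivial automorphism, the multipliers of these cycles are local coordinates on $\sM_d$ \cite{GOV19}.
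\item[(E)] The monodromy of the family $z^d+t$ induces all permutations of the $n$-cycles \cite{Bou92,LS94,Mor98}.
\end{enumerate}

Let $n$ be a prime, and put $N=N(n):=(d^n-d)/n$. We call a map \emph{$n$-degenerate} if it has fewer than $N$ cycles of length $n$. This is a Zariski closed condition on $\sM_d$. It holds exactly when the map has an $n$-cycle of multiplier $1$, or a fixed point whose multiplier is a primitive $n$th root of unity; see \cite[\S~4.1]{Sil07}. Different primes require different parabolic cycles, so a given map is $n$-degenerate for at most $m$ primes. In any family, the $n$-cycles form an unramified cover of degree $N$ of the set of parameters that are not $n$-degenerate.

\begin{lemma}\label{lem:alt}
Let $K/\C$ be finitely generated and let $f\in\Rat_d(K)$ be generic. For all large primes $n$, the image of $\Gal(\overline K/K)$ in $\Sym(\Cyc_n(f))$ contains the alternating group, and the multipliers of the $n$-cycles are pairwise distinct.
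\end{lemma}
\begin{proof}
Extend $K$ to the function field $K'$ of $\PGL_{2,K}$; this does not change the image of the Galois group. Conjugating $f$ by the generic M\"obius map gives an embedding $\C(\Rat_d)\subseteq K'$. The algebraic closure of $\C(\Rat_d)$ in $K'$ has some finite degree $e$. By (E), the Galois group over $\C(\Rat_d)$ is $\mathfrak S_N$, so our group has index at most $e$ in $\mathfrak S_N$. It contains the alternating group once $N>\max(e,4)$.

By double transitivity, the multipliers are then either all equal or pairwise distinct. For $n\geq3$ they are not all equal, since $|\rho_{12}(x)|\neq|\rho_{21}(x)|$ in Corollary~\ref{cor:roots}.
\end{proof}

\subsection{Parabolic parameters}
The three lemmas in this subsection adapt standard arguments. The first uses Thurston's contraction principle in the manner of Epstein \cite{Eps99}.

\begin{lemma}\label{lem:ram}
Let $n$ be a prime, and let $h\in\Rat_d(\C)$ have an $n$-cycle $O$ of multiplier $1$. Then every neighborhood of $h$ contains a loop of maps that are not $n$-degenerate, along which the $n$-cycles are permuted nontrivially.
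\end{lemma}
\begin{proof}
Write $O=\{z_l\}_{l\in\Z/n}$ with $h(z_l)=z_{l+1}$. We show that the equation $\tilde h^{\circ n}(z)=z$ has nonzero differential at $(h,z_0)\in\Rat_d\times\Pone$. Granting this, it defines a smooth germ, whose projection to $\Rat_d$ has degree at least two. The local monodromy is transitive on the sheets. Distinct sheets belong to distinct $n$-cycles, because $z_0$ has exact period $n$. The lemma follows.

Choose nonzero covectors $\omega_l$ at $z_l$ with $h^*\omega_{l+1}=\omega_l$. Let $B$ be the ramification divisor of $h$, which is disjoint from $O$. The map $\dot h\mapsto\xi=(dh)^{-1}\dot h$ identifies $T_h\Rat_d$ with the space of vector fields with poles bounded by $B$. By the chain rule, the derivative of $\tilde h^{\circ n}(z_0)$ in the direction $\dot h$, paired with $\omega_0$, is $\sum_l\omega_l(\xi(z_l))$.

Suppose that this sum vanishes for all $\xi$. By Serre duality, there is a quadratic differential $Q$ with $\operatorname{div}Q\geq B-O$ and with residue $\omega_l$ at each $z_l$. Since $Q$ vanishes on $B$, the critical points contribute no poles to $h_*Q$. Thus $h_*Q-Q$ is holomorphic on $\Pone$, and so it is zero. Equality then holds in $\int|h_*Q|\leq\int|Q|$. This forces $h^*Q=h^*h_*Q$ to be a positive constant multiple of $Q$.

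Let $z\in h^{-1}(O)$ have local degree $e$. Then $h^*Q$ has order $e-2$ at $z$, whereas $Q$ has order at least $e-1$ there unless $z\in O$. Hence $h^{-1}(O)=O$. This is impossible, as $d\geq2$ and $O$ contains no critical point.
\end{proof}

\begin{lemma}\label{lem:par}
Let $(h_y)$ be a holomorphic family over a complex manifold, and suppose that it is not stable. Then, for every large prime $n$, some $h_y$ has an $n$-cycle of multiplier $1$.
\end{lemma}
\begin{proof}
We may assume that the base is connected. Remove from $\Phi_{1,h_y}$ the roots that are independent of $y$. The parameters at which a remaining root has modulus $1$ form a closed set of real codimension at least one. By (C), some ball $U$ disjoint from this set meets the bifurcation locus. For large $n$, no fixed-point multiplier on $U$ is a primitive $n$th root of unity.

If the lemma fails, there are thus infinitely many primes $n$ for which $U$ contains no $n$-degenerate parameter. The points of these exact periods move holomorphically over $U$ without collisions. By (A) and (B), so do the Julia sets. This contradicts the choice of $U$.
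\end{proof}

\begin{lemma}\label{lem:arc}
Consider finitely many holomorphic families $(h_{j,y})$ over a connected complex manifold $Y$, each having a member with only simple fixed points. Let $y_0\in Y$, and for each $j$ let $z_j$ be a multiple fixed point of $h_{j,y_0}$. Then there is an open arc ending at $y_0$ along which each $h_{j,y}$ has an attracting fixed point tending to $z_j$.
\end{lemma}
\begin{proof}
Restrict to a small disc centered at $y_0$ on which all fixed points are simple except at the center. Fix $j$. The indices $1/(1-\rho)$ of the fixed points tending to $z_j$ are Puiseux series with a pole at the center. Along all but finitely many radii, the real part of each of them tends to $+\infty$ or $-\infty$. Their sum is bounded, since it is a contour integral of $dz/(z-h_{j,y}(z))$ around $z_j$. So one of the real parts tends to $+\infty$. Finally, $\operatorname{Re}\,1/(1-\rho)>1/2$ is equivalent to $|\rho|<1$. Choose a radius that works for every $j$.
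\end{proof}

\subsection{Proof of Theorem~\ref{thm:galois}}
Let $P$ be the given infinite set of primes. We discard finitely many of its elements whenever convenient.

Spread $f$ and $g$ out to families over a smooth irreducible variety $Z$ with function field $K$. For $n\in P$, the two covers by $n$-cycles are isomorphic over the open set where neither family is $n$-degenerate. This property passes to subvarieties. A general point of $Z$ lies on a smooth locally closed subvariety of dimension $m$ on which $[f]$ is \'etale, and it suffices to prove $[f]=[g]$ there. So we may assume that $[f]:Z\to\sM_d$ is \'etale. After shrinking $Z$, no $f_z$ has a nontrivial automorphism or is a flexible Latt\`es map.

Conjugation then gives a local isomorphism $Z\times\PGL_2\to\Rat_d$. If $g_z$ is not $n$-degenerate, its cover by $n$-cycles is trivial near $z$. Lemma~\ref{lem:ram} therefore gives, for $n\in P$,
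\begin{equation}\label{eq:star}
f_z\text{ has an $n$-cycle of multiplier }1\quad\Longrightarrow\quad g_z\text{ is $n$-degenerate}.
\end{equation}

\smallskip
\emph{Step 1: a parameter at which both maps have $m$ attracting cycles.}
We construct irreducible closed subsets $Z=Y_0\supset\cdots\supset Y_m$ with $\dim Y_j=m-j$, and primes $n_1,\ldots,n_m\in P$. They will be such that both families are $n_j$-degenerate on all of $Y_j$, while neither is $n_j$-degenerate on all of $Y_{j-1}$.

Suppose that $Y_{j-1}$ is given. By (C), $f$ is not stable on its smooth locus. Take $n_j\in P$ large. Then neither family is $n_j$-degenerate on all of $Y_{j-1}$, and Lemma~\ref{lem:par} gives a smooth point $z$ at which $f_z$ has an $n_j$-cycle of multiplier $1$. The nearby parameters in $Y_{j-1}$ at which $f^{\circ n_j}$ has a multiple fixed point close to a given point of this cycle form a hypersurface germ, the zero set of a discriminant. By \eqref{eq:star}, both families are $n_j$-degenerate on it. Let $Y_j$ be the Zariski closure of one of its branches.

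Degeneracy is a closed condition on $\sM_d$, so the closures of the sets $[g](Y_j)$ decrease strictly. Hence $[g]:Z\to\sM_d$ is dominant. Shrink $Z$ so that $g$ satisfies all the assumptions made on $f$. The situation, including \eqref{eq:star}, is now symmetric in $f$ and $g$.

Repeat the construction on the new $Z$. The primes $n_j$ are distinct, so at the point $Y_m$ each map has $m$ distinct parabolic cycles. Apply Lemma~\ref{lem:arc} to the iterates $f^{\circ n_j}$ and $g^{\circ n_j}$. We obtain a parameter $z_1$ at which both maps have $m$ attracting cycles.

\smallskip
\emph{Step 2: after pullback by any holomorphic map $Y\to Z$ from a complex manifold, the two families have the same bifurcation locus.}
Suppose that $g$ is stable on a small ball in $Y$. For all large primes $n$, the map at the center has $d^n-d$ repelling points of exact period $n$. The conjugacy on Julia sets transports them to every parameter in the ball. So $g$ is nowhere $n$-degenerate on the ball. By \eqref{eq:star} and Lemma~\ref{lem:par}, $f$ is stable there. The converse holds by symmetry.

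\smallskip
\emph{Step 3: matching the attracting cycles.}
Let $z\in Z$ be any parameter at which both maps have $m$ attracting cycles. Let $a_1,\ldots,a_m$ and $b_1,\ldots,b_m$ be the germs of their multipliers, for $f$ and $g$ respectively. By (D), each tuple is a coordinate system at $z$. We claim that, after renumbering the $b_i$,
\begin{equation}\label{eq:wedge}
da_i\wedge db_i\equiv0\qquad(1\leq i\leq m).
\end{equation}
The argument is the one used by Remmert and Stein for proper maps of polydiscs.

Mark a point on each of the $2m$ cycles. Consider the variety of parameters with $2m$ marked periodic points of these exact periods, with multipliers different from $1$, and lying in distinct cycles of each map. It is \'etale over $Z$. Let $X$ be its connected component containing the marked parameter $\tilde z$. Then $X$ is smooth and irreducible, and we have generically finite morphisms $\mathbf a=(a_i)$ and $\mathbf b=(b_i)$ from $X$ to $\C^m$.

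Let $W$ be the component of $\mathbf a^{-1}(\D^m)$ containing $\tilde z$. The family $f$ is stable on $W$, and by Step 2 so is $g$. Hence $\mathbf b(W)\subseteq\D^m$ by (B). By symmetry, $W$ is also a component of $\mathbf b^{-1}(\D^m)$. Thus $\max_j|b_j|=1$ on the boundary $\partial W$ of $W$ in $X$.

Let $V\subseteq\C^m$ be a dense Zariski open set over which $\mathbf a$ is a finite covering. Since $V\cap\D^m$ is connected, it is contained in $\mathbf a(W)$. Fix $i$, and take a small ball in $V$ centered on the face
\[
\{t\in\C^m\colon|t_i|=1,\ |t_l|<1\text{ for }l\neq i\}.
\]
The intersection of this ball with $\D^m$ is convex, so its lift to some sheet lies in $W$. Therefore $\partial W$ contains a piece of the smooth real hypersurface $|a_i|=1$. On a smaller piece, $|b_j|=1$ for one index $j$. There $d\log|a_i|$ and $d\log|b_j|$ are proportional, and so are their $(1,0)$-parts. The holomorphic form $da_i\wedge db_j$ thus vanishes on a real hypersurface, hence on $X$. The assignment $i\mapsto j$ is injective because $\mathbf a$ and $\mathbf b$ are coordinates at $\tilde z$. This proves \eqref{eq:wedge} on all of $X$.

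\smallskip
\emph{Step 4: for large $n\in P$, there is an automorphism $M_n$ of $\D$ fixing $1$ which carries the multipliers of the $n$-cycles of $f$ to those of $g$.}
Apply Step 3 at $z_1$. Let $\Lambda\subset X$ be the smooth locus of the irreducible curve through $\tilde z_1$ on which $a_1,\ldots,a_{m-1}$ are constant. By \eqref{eq:wedge}, $b_1,\ldots,b_{m-1}$ are constant on $\Lambda$ as well. So each family has $m-1$ persistent attracting cycles on $\Lambda$. The nonconstant regular function $a_m$ on $\Lambda$ takes values of modulus $1$, so $f$ is not stable on $\Lambda$.

Let $n\in P$ be large. By Lemma~\ref{lem:par} and \eqref{eq:star}, at some point of $\Lambda$ the map $f$ has an $n$-cycle of multiplier $1$ and $g$ is $n$-degenerate. Lemma~\ref{lem:arc} applies to $f^{\circ n}$ and $g^{\circ n}$ on $\Lambda$, since both maps are hyperbolic at $\tilde z_1$. It gives an arc along which each map has one more attracting cycle. Their multipliers $a$ and $b$ tend to $1$ along the arc. The new cycle of $f$ has length $n$, and that of $g$ has length $1$ or $n$.

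Let $U_n$ be the component of the common stable set in $\Lambda$ that contains the arc. On $U_n$, each map has exactly one attracting cycle besides the persistent ones. So $a,b:U_n\to\D$ are well defined, and they are local isomorphisms by (D). The sets $U_n$ are pairwise disjoint, since the new cycle of $f$ has length $n$. Let $\overline\Lambda$ be the smooth completion of $\Lambda$. Discarding finitely many $n$, we may assume that no $U_n$ contains a punctured neighborhood of a point of $\overline\Lambda\setminus\Lambda$.

Then $a:U_n\to\D$ is proper. Indeed, suppose that a sequence in $U_n$ converges to $y\in\overline\Lambda$, and that $a$ tends to $t\in\D$ along it. Near $y$, the multipliers of the $n$-cycles other than the persistent ones are given by finitely many Puiseux series. One of them must have limit $t$. So $f$ has $m$ attracting cycles on a punctured neighborhood of $y$, and this neighborhood lies in $U_n$. Hence $y\in\Lambda$. The limit cycle at $y$ is attracting. It differs from the persistent ones, because simple periodic points cannot collide. Thus $y\in U_n$. The same argument shows that $b$ is proper.

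It follows that $a$ and $b$ are isomorphisms onto $\D$. So $b=M_n(a)$ on $U_n$ for an automorphism $M_n$ of $\D$, and the arc shows that $M_n(1)=1$.

Now regard $a$ and $b$ as germs on $Z$ at the image of a point of $U_n$, and apply Step 3 there. The cycles numbered $1,\ldots,m-1$ are already matched by \eqref{eq:wedge}, so $da\wedge db\equiv0$. Thus $b$ is locally a function of $a$, and $b=M_n(a)$ holds as an identity of algebraic functions on $Z$. By Lemma~\ref{lem:alt}, the conjugates of $b$ over $\C(Z)$ are the $N$ distinct elements $M_n(\rho_f(O))$ with $O\in\Cyc_n(f)$. As $N>d+1$, they are not fixed-point multipliers. They are therefore the multipliers of the $N$ cycles of $g$ of length $n$.

\smallskip
\emph{Step 5: $M_n$ is the identity.}
Pass to an irreducible \'etale cover of an open subset of $Z$. We may then assume that the fixed-point multipliers $\lambda_0,\ldots,\lambda_d$ of $f$ and $\mu_0,\ldots,\mu_d$ of $g$ are regular functions, and that any two of the $d\lambda_i$ are everywhere independent.

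The map $t\mapsto1/(1-t)$ sends $\D$ to a half-plane and $1$ to $\infty$. Hence
\[
\frac1{1-M_n(t)}=\frac{\alpha_n}{1-t}+\beta_n,\qquad\alpha_n>0,\quad\beta_n\in\C.
\]
The index formulas for $f^{\circ n}$ and $g^{\circ n}$ now give
\begin{equation}\label{eq:index}
\sum_{i=0}^d\frac1{1-\mu_i^n}=\alpha_n\sum_{i=0}^d\frac1{1-\lambda_i^n}+1-\alpha_n-nN\beta_n.
\end{equation}

Fix $i$. The function $\lambda_i$ omits only finitely many values. So for large $n\in P$, it equals a primitive $n$th root of unity on some irreducible hypersurface. The right side of \eqref{eq:index} has a pole there, so some $\mu_j$ is constant on that hypersurface. For one $j$, the algebraic form $d\lambda_i\wedge d\mu_j$ therefore vanishes on infinitely many hypersurfaces, and hence identically. The $\mu_j$ are nonconstant, so $i\mapsto j$ is injective. After renumbering, $\mu_i$ is locally a function of $c_i=1/(1-\lambda_i)$.

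The $c_i$ satisfy no relation other than $\sum_ic_i=1$. If a sum $\sum_ih_i(c_i)$ of holomorphic functions is constant, then $h_i'(c_i)=h_j'(c_j)$ for all $i,j$. Since $d\geq2$, each $h_i$ is then affine. Applied to $\sum_i1/(1-\mu_i)=1$, this shows that $\mu_i=\phi_i(\lambda_i)$ for a M\"obius map $\phi_i$ fixing $1$. Applied to \eqref{eq:index}, it shows that
\begin{equation}\label{eq:poles}
\frac1{1-\phi_i(t)^n}-\frac{\alpha_n}{1-t^n}
\end{equation}
is an affine function of $1/(1-t)$, and so has no pole other than $t=1$.

Consequently $\phi_i$ permutes the $n$th roots of unity. It maps the unit circle to itself, preserves or reverses the cyclic order, and fixes $1$. Hence $\phi_i(t)=t$ or $\phi_i(t)=1/t$. In the second case the poles of \eqref{eq:poles} cancel only if $\alpha_n=-1$, which is excluded. Thus $\mu_i=\lambda_i$ for all $i$, and $\alpha_n=1$. Then \eqref{eq:index} gives $\beta_n=0$.

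We have shown that $f$ and $g$ have the same multipliers in periods $1$ and $n$. So $S_n(f)=S_n(g)$, and Theorem~\ref{thm:main} gives $[f]=[g]$.\qed

\section{Reconstruction from lengths}\label{sec:length}
\subsection{A multiplicative relation}
Let $W_n\subseteq\sM_d^4$ be the set of quadruples $([f_1],\ldots,[f_4])$ for which the roots $\theta_{j,l}$ of the polynomials $\Phi_{n,f_j}$ can be numbered so that
\[
\theta_{1,l}\,\theta_{2,l}=\theta_{3,l}\,\theta_{4,l}\qquad(1\leq l\leq d^n+1).
\]
Numbering the roots is a finite cover, so $W_n$ is Zariski closed and defined over $\Q$. If $L_n(f)=L_n(g)$, then $([f],[\overline f],[g],[\overline g])\in W_n$.

\begin{proposition}\label{prop:four}
Let $K/\C$ be finitely generated, and let $f_1,\ldots,f_4\in\Rat_d(K)$ with $f_1$ and $f_2$ generic. If $([f_1],\ldots,[f_4])\in W_n$ for infinitely many primes $n$, then $[f_1]=[f_3]$ or $[f_1]=[f_4]$.
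\end{proposition}
\begin{proof}
Enlarge $K$ so that the fixed points of all four maps are $K$-rational. Let $n$ be one of the given primes, taken large. Then each set $X_j:=\Cyc_n(f_j)$ has $N\geq7$ elements. Let $G$ be the image of $\Gal(\overline K/K)$ in $\prod_j\Sym(X_j)$. By Lemma~\ref{lem:alt}, its image in $\Sym(X_1)$ contains $\Alt(X_1)$. Let $H$ be minimal among the normal subgroups of $G$ with this property. Then $H=[H,H]$, so $H$ acts on every $X_j$ by even permutations.

Let $H_j$ be the kernel of the action of $H$ on $X_j$. It is normal in $G$, and its image in the simple group $H/H_1=\Alt(X_1)$ is either everything or trivial. In the first case $H_j=H$ by minimality. In the second case $H_j\subseteq H_1$, and $\#(H/H_j)\leq N!/2$ forces $H_j=H_1$. Let $J$ be the set of indices of the second kind, so that $1\in J$.

For $j\in J$, we obtain an isomorphism $\Alt(X_1)\simeq\Alt(X_j)$. Since $N\geq7$, it is induced by a unique bijection $X_1\to X_j$. This is the only $H$-equivariant bijection between these sets. As $H$ is normal, it is also $G$-equivariant. The same set $J$ occurs for infinitely many $n$, and we now consider only these $n$. Theorem~\ref{thm:galois} gives $[f_j]=[f_1]$ for every $j\in J$.

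It remains to exclude $J\subseteq\{1,2\}$. Assume this inclusion. Take $O\in X_1$ and a relation
\[
\rho_{f_1}(O)\,\theta_2=\theta_3\,\theta_4,
\]
where $\theta_j$ is a root of $\Phi_{n,f_j}$. The group $H$ fixes the right side, and $\theta_2\neq0$ by Corollary~\ref{cor:roots}. It does not fix $\rho_{f_1}(O)$, by Lemma~\ref{lem:alt}. So it does not fix $\theta_2$. Hence $2\in J$ and $\theta_2\notin K$. Then $[f_2]=[f_1]$, and $\theta_2=\rho_{f_1}(O')$ for some $O'\in X_1$.

If $O'\neq O$, an element of $H$ fixing $O'$ and moving $O$ changes the left side. If $O'=O$, the left side is $\rho_{f_1}(O)^2$, whose $H$-orbit has at least $N/2$ elements. Both cases are contradictions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:length}}
By Noetherianity, there is a finite set $P_0\subset P$ with
\[
W:=\bigcap_{n\in P}W_n=\bigcap_{n\in P_0}W_n.
\]
Project each irreducible component of $W_\C$ to the first factor and to the second factor. Let $\sE$ be the union of the closures of those projections that are not dense. It is a proper closed subset of $\sM_d$. It is defined over $\Q$ because $W$ is, so it is stable under complex conjugation.

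Let $[f]\notin\sE(\C)$, and suppose that $L_n(f)=L_n(g)$ for $n\in P_0$. Then $([f],[\overline f],[g],[\overline g])$ lies on a component $Z$ of $W_\C$. Neither $[f]$ nor $[\overline f]$ is in $\sE$, so the first two projections of $Z$ are dominant. Over a finite extension of $\C(Z)$, the generic point of $Z$ is represented by four maps to which Proposition~\ref{prop:four} applies. Thus the first projection of $Z$ coincides with the third or with the fourth. This means that $[f]=[g]$ or $[f]=[\overline g]$.\qed

\section{Applications and questions}\label{sec:app}
\subsection{Applications}
The next two statements are cases of Theorem~\ref{thm:main}. The first sharpens \cite[Corollary~5.1]{Zha26}, and the second answers \cite[Question~5.6]{Zha26}.

\begin{corollary}
For all $d,n\geq2$, the coordinates of $S_n$ generate the field $\Q(\sM_d)$. In particular, every level of the multiplier spectrum is a rational function of $S_n$ over $\Q$.
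\end{corollary}

\begin{corollary}
For $n_2>n_1\geq1$, the morphism $(S_{n_1},S_{n_2})$ is generically injective over every algebraically closed field. In characteristic zero it is birational to the closure of its image.
\end{corollary}

\subsection{Limitations and open questions}
In small degrees, lengths of periods one and two give too few real numbers to determine a map.

\begin{proposition}\label{prop:false}
Let $d\in\{3,4\}$. Every nonempty open subset of $\sM_d(\C)$ contains classes $[f]$ and $[g]$ with $L_1(f)=L_1(g)$, $L_2(f)=L_2(g)$, and $[g]\notin\{[f],[\overline f]\}$.
\end{proposition}
\begin{proof}
In the given set, choose a small ball that is disjoint from its complex conjugate and on which the cycles of lengths one and two can be labeled continuously. On this ball, $(L_1,L_2)$ factors through a continuous map to $\R^{d+1+\binom d2}$. The source and target have real dimensions $8$ and $7$ if $d=3$, and $12$ and $11$ if $d=4$. By invariance of domain, the map is not injective.
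\end{proof}

\begin{question}
Can the levels in Theorem~\ref{thm:length} be bounded explicitly in terms of $d$? Does a single sufficiently large level suffice?
\end{question}

The level $S_n$ involves all cycles of length dividing $n$, and Lemma~\ref{lem:ind} uses the fixed points among them.

\begin{question}
For which pairs $(d,n)$ is a generic map determined by the multipliers of its cycles of exact length $n$?
\end{question}

\end{document}
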